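# Exact competitive ratios for online covering, vertex cover and hypergraph matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal competitive ratio of online covering linear programs with at most $d$ variables per constraint, and hence of online fractional set cover with frequency $d$. For every $d\ge2$ it equals

$$c_d=\inf_{\beta>0}\ \beta\Big(1+\frac{d}{e^\beta-1}\Big).$$

The same lower-bound construction shows that Wang and Wong's 1.901-competitive algorithm for online vertex cover under general vertex arrivals is optimal. We also determine the optimal ratio of online fractional hypergraph matching for every rank.

## 1. Previous work and results

All competitive ratios are written as numbers at least 1. Our lower bounds hold for randomized algorithms against an oblivious adversary, even if an additive constant is allowed. We have $c_2=2$, $c_3\approx2.7456$, $c_4\approx3.2187$, and $c_d=\ln d+\ln\ln d+1+o(1)$.

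### Covering

Constraints $\sum_v\alpha_vy_v\ge1$ arrive one at a time. The coefficients are nonnegative, and each constraint has between 1 and $d$ nonzero ones. The algorithm must keep $y\ge0$ feasible and may never decrease a variable. It pays $\sum_vf_v(y_v)$. Linear costs and 0/1 coefficients give *online fractional set cover with frequency $d$*.

The optimal ratio for linear costs was known to be $\Theta(\log d)$, by work of Alon et al. [1], Buchbinder and Naor [2], and Gupta and Nagarajan [3]. The classical lower bound is the harmonic number $H_d$. Ratio $d$ is also achievable [4]. The case $d=2$ was settled in 2026, with ratio 2 [5]. To my knowledge, the exact ratio was not known for any $d\ge3$.

**Theorem 1.** *Let $d\ge2$. Suppose each $f_v$ is convex, strictly increasing and piecewise linear, with $f_v(0)=0$. Then online covering has a deterministic $c_d$-competitive algorithm. No algorithm has a smaller ratio, even for unit-cost fractional set cover.*

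For set cover, the algorithm is the classical multiplicative update with tuned parameters. The new parts are the lower bound, and the attainment of the same constant for arbitrary coefficients and convex costs.

### Vertex cover

Under *general vertex arrivals*, each vertex arrives with its edges to earlier vertices. The algorithm maintains a nondecreasing fractional vertex cover. Wang and Wong [6] achieved the ratio

$$\gamma=1+\min_{k>1}\Big(\frac{k+1}2\Big)^{\frac{k+1}{2k}}\Big(\frac{k-1}2\Big)^{\frac{k-1}{2k}}\approx1.9008$$

and proved a lower bound of 1.753. Lu [7] recently raised the lower bound to $1+\sqrt e/2\approx1.824$. The dual matching problem was settled in [8], but lower bounds for matching do not automatically transfer to covering.

**Theorem 2.** *The optimal ratio of online fractional vertex cover under general vertex arrivals is exactly $\gamma$. The lower bound holds on bipartite graphs whose sides are announced.*

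On such graphs, fractional covers can be rounded online without loss [6]. So $\gamma$ is also the optimal ratio of randomized integral algorithms there.

### Hypergraph matching

Offline vertices have capacity 1. An edge $e$ contains between 1 and $d$ of them and has a value $p_e\in[1,\theta]$, where $\theta$ is known. When $e$ arrives, the algorithm irrevocably fixes $x_e\ge0$, subject to the capacities. It maximizes $\sum_ep_ex_e$ and is compared with the fractional optimum.

Under *edge arrivals*, edges come one at a time. Under *vertex arrivals*, an online vertex brings a finite list of edges and the additional constraint $\sum x_e\le1$ over that list. With $\theta=1$, the latter is matching on $(d+1)$-uniform hypergraphs.

For $\theta=1$, the following exact ratios were known:

- 2 for edge arrivals with $d=2$ (Gamlath et al. [9]);
- $e/(e-1)$ for vertex arrivals with $d=1$ (Karp, Vazirani and Vazirani [10]);
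- $(e+1)/(e-1)$ for vertex arrivals with $d=2$ (Borst, Kashaev and Koh [11]).

For large $d$, Tröbst and Udwani [12] proved an upper bound of $(\ln d+\ln\ln d)/(1-1/\ln d)$ and a lower bound of $(1-o(1))\ln d$.

**Theorem 3.** *Let $r$ be the larger root of $(r+d-1)^2=d\,c_d\,\theta\,r$, and put*

$$C_{d,\theta}=1+\ln r+\frac{d-1}r.$$

*The optimal ratio is exactly $C_{d,\theta}$ under edge arrivals for all $d\ge2$, and under vertex arrivals for all $d\ge3$. It is attained deterministically, and $C_{d,1}=c_d$.*

In particular, fractional matching on $k$-uniform hypergraphs under vertex arrivals has optimal ratio $c_{k-1}$ in all the remaining cases $k\ge4$.

### Method

We build on an idea of Tan, Yu, Boutaba and Leon-Garcia [13], who study the sale of a single resource with convex production cost. They derive sufficient conditions for a threshold policy. Separately, they derive necessary conditions from nested instances in which the price keeps rising and may stop at any time. The two systems coincide, which gives the exact ratio.

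We apply this idea to many interacting resources. Each resource gets its own rising-price instance, in which the price starts at $S$ and reaches $w\ge S$ with probability $S/w$. Its peak is therefore $S/U$, with $U$ uniform. We couple these instances so that the resulting necessary conditions match the sufficient ones. For covering, the "price" of a variable is its conditional probability of belonging to a hidden cover. Section 4 turns such a coupling into an actual input.

We use one external result.

**Mixability theorem** (Wang and Wang [14]). *Suppose a distribution on $[a,m]$ has a nonincreasing density and mean at least $a+(m-a)/d$. Then there are $d$ random variables, each with this distribution, whose sum is almost surely constant.*

## 2. The constant and a coupling

Write $c=c_d$ and $C=C_{d,\theta}$.

**Lemma 4.** *There are $0<a\le m$ such that*

$$m+(d-1)a=1,\qquad a\le\frac1{2(d-1)},\qquad c=\int_0^1\frac{du}{a+(m-a)u}=\frac1{dam}.$$

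*If $d\ge3$, then $c(m-a)>1$.*

*Proof.* For $d=2$, we have $c=\inf_\beta\beta\coth(\beta/2)=2$. Take $a=m=1/2$.

For $d\ge3$, the derivative of $\beta(1+d/(e^\beta-1))$ has the sign of

$$G(\beta)=(e^\beta-1)^2-d\big((\beta-1)e^\beta+1\big).$$

Here $G(0)=0$ and $G(\beta)\to\infty$. The derivative $G'=e^\beta(2(e^\beta-1)-d\beta)$ is first negative and then positive. So $G$ has a unique positive root $\beta$, which is the minimizer. Since $G(1)=(e-1)^2-d<0$, we have $\beta>1$.

Put $q=e^\beta$, $a=1/(q+d-1)$ and $m=qa$. Then $c=\beta/(m-a)$, which equals the stated integral. The equation $G(\beta)=0$ reads $d\beta q=(q-1)(q+d-1)$, and this gives $c=1/(dam)$. Substituting $\ln q\ge2(q-1)/(q+1)$ into the same equation gives $(q-1)(q-d+1)\ge0$. Hence $q\ge d-1$, which is the bound on $a$. ∎

These identities give $c=\ln q+1/m$ and $q=dcm^2$. As $d\to\infty$, we have $c\to\infty$ and $m\ge1/2$, so $q/d\to\infty$ and $m\to1$. Thus $c=\ln(dc)+1+o(1)$, which gives the expansion in Section 1.

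**Lemma 5.** *There are random variables $U_1,\dots,U_d$, each uniform on $(0,1)$, such that $Q=\sum_i am/U_i$ satisfies*

$$Q\ge1\ \text{ almost surely},\qquad c\,\mathbb E\min(\theta,Q)=C.$$

*In particular $C\ge c$, with equality when $\theta=1$.*

*Proof.* With probability $da$, choose a uniform index $i$ and a uniform $x\in(0,a)$. Set $U_i=x$, and set $U_j=1-(d-1)x$ for $j\ne i$. Then

$$Q=\frac{am}{x(1-(d-1)x)}\ge1,$$

because the denominator increases on $(0,a]$ to $am$.

With the remaining probability $m-a$, consider the law of $am/U$ for $U$ uniform on $[a,m]$. It has a decreasing density on $[a,m]$ and mean $amc=1/d=a+(m-a)/d$. By the mixability theorem, we can take each $U_i$ uniform on $[a,m]$ with $Q=1$. Overall, each $U_i$ is uniform on $(0,1)$.

Choose $\xi\in(0,a]$ and $\eta=1-(d-1)\xi$ so that

$$\xi\eta=am/\theta.\tag{1}$$

Then $\eta/\xi\ge d-1$ is the root $r$ of Theorem 3, so $C=1/\eta+\ln(\eta/\xi)$. Finally,

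$$c\,\mathbb E\min(\theta,Q)=\ln\frac ma+\frac{\theta\xi}{am}+\int_\xi^a\frac{dx}{x(1-(d-1)x)}=\frac1\eta+\ln\frac\eta\xi.\qquad∎$$

This type of coupling comes from risk aggregation [14]. For $d\ge3$, the number $c_d$ is also Vovk and Wang's sharp constant for combining $d$ dependent p-values by their harmonic mean [15].

## 3. The covering algorithm

We treat each marginal unit of each variable separately. The windows below are truncated as in knapsack-cover inequalities [16].

**State.** For each $v$, keep a nonincreasing, right-continuous step function $u_v:[0,\infty)\to[0,1]$, initially zero. Output $y_v=\int u_v$. Let $[0,\ell_v)$ be the set on which $u_v=1$.

Let $f'_v>0$ be the right derivative of $f_v$, which has finitely many steps on each bounded interval. Define

$$K=\sum_v\int f'_v(z)u_v(z)\,dz.$$

Then $K\ge\sum_vf_v(y_v)$. Indeed, since $f'_v$ is nondecreasing,

$$\int f'_v\cdot\big(u_v-\mathbf 1_{[0,y_v)}\big)\ \ge\ f'_v(y_v)\int\big(u_v-\mathbf 1_{[0,y_v)}\big)=0.$$

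**Update.** While the current constraint is violated, run the following phase.

1. Put $\Delta=1-\sum_v\alpha_v\ell_v>0$. For each $v$ with $\alpha_v>0$, let $I_v=[\ell_v,\ell_v+\Delta/\alpha_v)$. These quantities stay fixed during the phase.
2. For all such $v$ and all $z\in I_v$, increase $u_v(z)$ according to
$$f'_v(z)\,\frac{du_v(z)}{d\tau}=\alpha_v\big(a+(m-a)u_v(z)\big).$$
3. End the phase when the constraint holds, or when some $u_v(z)$ with $z\in I_v$ reaches 1.

Each $u_v$ remains a nonincreasing step function, because $f'_v$ is a nondecreasing step function.

**Termination.** Each phase has finite length because $a>0$. The right endpoint of $I_v$ is $(1-\sum_{v'\ne v}\alpha_{v'}\ell_{v'})/\alpha_v$, which never increases while one constraint is processed. The left endpoint never decreases. So successive windows of $v$ are nested.

Partition the first window of each $v$ into finitely many intervals on which $u_v$ and $f'_v$ are constant. Then $u_v$ stays constant on the intersection of each such interval with the current window. A phase that leaves the constraint violated raises one of these intersections to 1, and that interval meets no later window. So there are finitely many phases.

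**Analysis.** Let $y^*$ satisfy all the constraints, and define

$$\Phi=\sum_v\int_0^{y_v^*}f'_v(z)\int_{u_v(z)}^1\frac{du}{a+(m-a)u}\,dz\ \ge0.$$

Initially $\Phi=c\sum_vf_v(y_v^*)$. During a phase,

$$-\frac{d\Phi}{d\tau}=\sum_v\min\{\Delta,\ \alpha_v(y_v^*-\ell_v)_+\}\ge\Delta,$$

because $\sum_v\alpha_v(y_v^*-\ell_v)\ge\Delta$. Also $\int_{I_v}u_v\le y_v-\ell_v$ and $\sum_v\alpha_vy_v\le1$, so

$$\frac{dK}{d\tau}\le da\Delta+(m-a)\sum_v\alpha_v(y_v-\ell_v)\le(da+m-a)\Delta=\Delta.$$

Thus $K+\Phi$ never increases, and the cost is at most $c\sum_vf_v(y_v^*)$. This proves the upper bound of Theorem 1. ∎

## 4. From couplings to hard covering instances

A *$d$-coupling* is a random tuple $(S_i,U_i)_{i\in[d]}$, with $S_i\in[0,1]$ and $U_i\in(0,1]$, that has the following property. If $I$ is an independent uniform index, then $U_I$ is uniform and independent of $S_I$. Put $W_i=S_i/U_i$.

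**Proposition 6.** *Consider a $d$-coupling with $\mu=\mathbb E\sum_iS_i>0$.*

*(a) If $\sum_iW_i\ge1$ almost surely, then no algorithm for unit-cost fractional set cover with frequency $d$ has ratio below $1/\mu$.*

*(b) If $d=2$ and $S_1+W_2\ge1$ almost surely, then no algorithm for fractional vertex cover under general vertex arrivals has ratio below $1/\mu$. This holds on bipartite graphs with announced sides.*

*Both bounds hold even against the integral optimum.*

Take $S_i=am$ and the $U_i$ of Lemma 5. Then $1/\mu=c$, so part (a) completes the proof of Theorem 1.

*Proof of Proposition 6.*

**Step 1: a random walk on sets.** Fix $N\ge2$. For distinct $i,j\in[N]$, the *copying map* sends $Z\subseteq[N]$ to $Z\cup\{i\}$ if $j\in Z$, and to $Z\setminus\{i\}$ otherwise. This is a step of the Moran model from population genetics. Copying maps preserve unions and fix $[N]$.

Suppose we apply a uniformly random copying map to a fixed $k$-set, or a fixed copying map to a uniformly random $k$-set. In either case, the size changes by $+1$ and by $-1$ with probability $k(N-k)/(N(N-1))$ each. Otherwise it is unchanged.

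Let $X$ be the Markov chain on $\{0,\dots,N\}$ with these transitions. Write $\mathbb P_s$ for its law when started at $s$, $\tau_k$ for the first time it is at $k$, and $X^*$ for its maximum. By gambler's ruin,

$$\mathbb P_s(X^*\ge k)=\mathbb P_s(\tau_k<\infty)=\frac sk\quad(1\le s\le k\le N),\qquad \lim_{t\to\infty}\mathbb P_s(X_t\ne0)=\frac sN.$$

**Step 2: discretizing the coupling.** Put

$$A_i=\min\{N,\lceil(N+d)S_i\rceil\},\qquad M_i=\min\{N,\lfloor A_i/U_i\rfloor\}\ge A_i.$$

Given $A_I=s$, the variable $M_I$ has the law of $X^*$ under $\mathbb P_s$. If $M_i<N$, then $M_i>(N+d)W_i-1$. Hence, almost surely,

$$\sum_iM_i\ge N\ \text{ in case (a)},\qquad A_1+M_2\ge N\ \text{ in case (b)}.\tag{2}$$

Also $\mathbb EA_I/N\to\mu/d$ as $N\to\infty$. Call $(s,k)$ *admissible* if $\mathbb P(A_I=s)>0$ and either $1\le s\le k\le N$ or $s=k=0$.

**Step 3: the input.** Take large integers $L$ and $T$, and let $n_s=2\lceil L\,\mathbb P(A_I=s)\rceil$. There is one variable, or vertex, for each tuple

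$$v=(s,j,\sigma,g_1,\dots,g_T).$$

Here $s\in\{0,\dots,N\}$ is a starting size, $j\in[n_s]$ is a copy index, $\sigma\in[T]$ is a birth time, and each $g_t$ is a permutation of $[N]$. We normalize costs by $n=2LT(N!)^T$.

The adversary draws independent uniform copying maps $\varphi_1,\varphi_2,\dots$, shared by all vertices. Each vertex carries the sets

$$Z_\sigma(v)=g_\sigma([s]),\qquad Z_{t+1}(v)=g_{t+1}\big(\varphi_t(Z_t(v))\big).$$

For the analysis we continue this forever, taking $g_t$ to be the identity for $t>T$. For each fixed $v$, the sizes $|Z_t(v)|$ follow the chain $X$.

A set of vertices is *$t$-good* if its members are all born by time $t$, they have the same *future* $(g_{t+1},\dots,g_T)$, and their sets $Z_t$ cover $[N]$. The input has rounds $t=1,\dots,T$.

- In case (a), round $t$ presents the constraint $\sum_{v\in e}y_v\ge1$ for every $t$-good set $e$ of at most $d$ vertices.
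- In case (b), the side of a vertex is the parity of $j$. In round $t$, the vertices born at time $t$ arrive in a fixed order. Each is joined to every earlier vertex on the other side with which it forms a $t$-good pair.

The input through round $t$ is determined by $\varphi_1,\dots,\varphi_{t-1}$.

**Step 4: the optimum.** A $t$-good set stays good at all later times, because the same maps are applied to all its members. So $\{v:Z_T(v)\ne\emptyset\}$ is an integral cover. Its expected size is

$$(N!)^T\sum_sn_s\sum_{\sigma=1}^T\mathbb P_s(X_{T-\sigma}\ne0).$$

Therefore

$$\limsup_{L\to\infty}\ \limsup_{T\to\infty}\ \frac{\mathbb E\,\mathrm{OPT}}n\le\frac{\mathbb EA_I}N.\tag{3}$$

**Step 5: symmetry.** For admissible $(s,k)$, let $R_t(s,k)$ be the set of vertices with starting size $s$ whose size equals $k$ for the first time at time $t$. In particular, $R_t(s,s)$ consists of vertices born at time $t$.

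*Claim.* Fix $t\le T$ and all the maps $\varphi$. Also fix a copy index $j$, a future, and a $k$-set $Z$. The number of $v\in R_t(s,k)$ with this index, this future and $Z_t(v)=Z$ is

$$(N!)^t\,\mathbb P_s(\tau_k<t)\Big/\binom Nk.\tag{4}$$

To prove this, fix $\sigma\le t$ and choose $g_1,\dots,g_t$ independently and uniformly. Each step ends with a fresh uniform permutation. So, given the sizes so far, the current set is uniform among sets of its size. By Step 1, the sizes follow $X$. The probability of the event being counted is thus $\mathbb P_s(\tau_k=t-\sigma)/\binom Nk$. Summing over $\sigma$ gives (4).

Fix $\varepsilon\in(0,1)$. Choose $T_0$, independent of $L$ and $T$, such that

$$\mathbb P_s(\tau_k<T_0)\ge(1-\varepsilon)\,\mathbb P_s(\tau_k<\infty)$$

for all admissible pairs.

Now fix a deterministic algorithm, and let $y(t)$ be its solution after round $t$. Define the number $Y(s,k)$ by averaging $y_v(t)$ over $v\in R_t(s,k)$, taking the expectation, and then averaging over $T_0\le t\le T$.

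Let $(s_i,k_i)_{i\in[d]}$ be admissible pairs with $\sum_ik_i\ge N$. In case (b), assume also that $k_1=s_1$. We show that

$$\sum_iY(s_i,k_i)\ge1.\tag{5}$$

Fix $t\in[T_0,T]$ and the maps $\varphi$. Take sets of sizes $k_i$ that cover $[N]$, and apply one common uniform permutation to them. Choose a common uniform future. In case (b), also assign opposite sides to the two indices at random. Then choose $v_i$ uniformly among the members of $R_t(s_i,k_i)$ with these data.

By (4), each $v_i$ is uniform in $R_t(s_i,k_i)$. The set $\{v_1,\dots,v_d\}$ is $t$-good, and in case (b) the vertex $v_1$ is born at time $t$. So this set has been presented by the end of round $t$, and $\sum_iy_{v_i}(t)\ge1$. Averaging gives (5).

**Step 6: the algorithm's cost.** For admissible $(s,x)$, let $\rho(s,x)$ be an integer $k\in[s,x]$ that maximizes $Y(s,k)$. By (2) and (5), we have $\sum_iY(A_i,\rho(A_i,M_i))\ge1$ almost surely. Hence

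$$\mathbb E\,Y\big(A_I,\rho(A_I,M_I)\big)\ge1/d.\tag{6}$$

Let $v$ have starting size $s$, and put $X^*(v)=\max_{t\ge\sigma}|Z_t(v)|$. Since $y_v$ never decreases,

$$y_v(T)\ge\sum_{t=T_0}^T\sum_ky_v(t)\,\mathbf 1[v\in R_t(s,k)]\,\mathbf 1[\rho(s,X^*(v))=k],$$

because at most one term on the right is nonzero.

Condition on $\varphi_1,\dots,\varphi_{t-1}$. This determines $y_v(t)$ and the first indicator. If $v\in R_t(s,k)$, then its current size $k$ is its maximum so far. By the Markov property, $X^*(v)$ then has the $\mathbb P_s$-law of $X^*$ conditioned on $X^*\ge k$. Since $\rho(s,X^*)=k$ implies $X^*\ge k$, the second indicator has conditional expectation

$$\mathbb P_s\big(\rho(s,X^*)=k\big)\big/\mathbb P_s(\tau_k<\infty).$$

By (4), $|R_t(s,k)|=n_s(N!)^T\,\mathbb P_s(\tau_k<t)$. Summing over $v$ and using (6),

$$\begin{aligned}\mathbb E\,\mathrm{ALG}&\ge(1-\varepsilon)(T-T_0)(N!)^T\sum_sn_s\sum_k\mathbb P_s\big(\rho(s,X^*)=k\big)\,Y(s,k)\\&\ge(1-\varepsilon)\Big(1-\frac{T_0}T\Big)\frac nd.\end{aligned}$$

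The input distribution does not depend on the algorithm, so the same bound holds for randomized algorithms. Compare it with (3), letting $T\to\infty$, $L\to\infty$, $\varepsilon\to0$ and $N\to\infty$ in that order. The ratio is at least $1/\mu$. An additive constant has no effect because $n\to\infty$. ∎

## 5. Vertex cover: proof of Theorem 2

### The threshold function

For $\kappa>0$, let $P(t)=\kappa+t(1-t)$ and

$$F_0(\kappa)=\sqrt\kappa\,\exp\Big(\frac12\int_0^1\frac{t\,dt}{P(t)}\Big).$$

With $k=\sqrt{1+4\kappa}$, the integral equals $\frac1k\ln\frac{k+1}{k-1}$. So $F_0$ is the expression minimized in the definition of $\gamma$. It tends to 1 as $k\to1$, tends to infinity as $k\to\infty$, and is below 1 at $k=1.2$. Hence it has a minimizer $\kappa>0$, which we fix. Differentiating $\ln F_0$ gives

$$\int_0^1\frac{t\,dt}{P(t)^2}=\frac1\kappa.\tag{7}$$

Define

$$F(t)=F_0\exp\Big(-\int_0^t\frac{x\,dx}{P(x)}\Big),\qquad h(t)=\frac{F(t)}{F(t)+1-t},\qquad s(t)=1-h(1-t).$$

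Thus $\gamma=1+F(0)$. We have $F(t)F(1-t)=P(t)$, since the two sides agree at 0 and have the same logarithmic derivative. Using $1/h(t)=1+(1-t)/F(t)$ and $1/s(t)=1+F(1-t)/t$, we obtain

$$F'(t)=-\frac t{F(1-t)},\qquad-\Big(\frac1h\Big)'(t)=\frac\kappa{F(t)P(t)},\qquad\frac1{s(t)}-\frac1{h(t)}=\frac\kappa{tF(t)}.\tag{8}$$

In particular, $h$ increases strictly to $h(1)=1$, and $s<h$.

### The upper bound

For completeness we recall the argument of Wang and Wong [6]. When $v$ arrives, take the largest $x\in[0,1]$ with $\sum_{u\sim v}(x-y_u)_+\le F(x)$. Raise each neighbour to at least $x$, and set $y_v=1-x$.

Fix an integral cover. If $v$ belongs to it, charge the cost of the step to $v$. This cost is at most $F(x)+1-x$.

Otherwise all neighbours of $v$ belong to the cover. Either $x=1$ or their total increase is $F(x)$, so the step costs exactly $1/h(x)$ times their total increase. Charging each neighbour at rate $1/h(y)$ as its value passes $y\le x$ pays for this.

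A cover vertex that arrived with threshold $x$ is therefore charged at most

$$F(x)+1-x+\int_{1-x}^1\frac{dy}{h(y)}.$$

By (8), this is constant in $x$, and at $x=0$ it equals $\gamma$.

The same bound holds against a fractional cover $y^*\in[0,1]^V$. In each step, charge a fraction $y^*_v$ of the cost in the first way and the rest in the second way, using $1-y^*_v\le y^*_u$ for neighbours $u$.

### The lower bound

We construct a 2-coupling with $S_1+W_2\ge1$ and $\mu=1/\gamma$. Put

$$D(t)=\int_0^t\frac{x\,dx}{P(x)^2},\qquad B(t)=F(t)D(t).$$

Then $D(t)+D(1-t)=1/P(t)$, because the derivatives agree and the values at 0 agree by (7). It follows that

$$B'(t)=\frac{tF(t)D(1-t)}{P(t)}\ge0,\qquad B(0)=0,\qquad B(1)=\frac{F(1)}\kappa=\frac1{F(0)}.$$

By the symmetry of $P$ and by (7),

$$\int_0^1\frac{\kappa D(x)}{P(x)}\,dx=\frac\kappa2\int_0^1\frac{dx}{P(x)^2}=1.\tag{9}$$

Define a finite measure $\nu$ with two parts.

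- The first part consists of points $(t,U)\in(0,1)^2$ with the bounded density $B'(t)/s(t)$. Such a point has $S=s(t)$.
- The second part has total mass $B(1)$. On it, $S=0$ and $U$ is uniform.

Under normalized $\nu$, the variable $U$ is uniform and independent of $S$. Also $\int S\,d\nu=B(1)$. As before, put $W=S/U$. We divide the points into two kinds and give each point a label $x\in[0,1]$.

*Early points.* A point of the first part is early if $W<h(t)$, and its label is $x=1-t$. By (8), the density of these labels is

$$\frac{B'(t)}{s(t)}\Big(1-\frac{s(t)}{h(t)}\Big)=\frac{\kappa D(x)}{P(x)}.$$

All points of the second part are early and have label 1. An early point with label $x$ has $S=1-h(x)$.

*Late points.* All other points are late. A late point has label $x=h^{-1}(\min\{W,1\})\ge t$, so $W\ge h(x)$. Given $t$, the probability that $W\ge h(x)$ is $s(t)/h(x)$ for $x\ge t$. Hence the late labels have an atom of mass $B(1)$ at 1. Below 1 their density is

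$$-\Big(\frac1h\Big)'(x)\int_0^xB'(t)\,dt=\frac{\kappa D(x)}{P(x)}.$$

So the two kinds have the same label measure. By (9), its total mass is $1+B(1)$.

Draw a label from this measure, normalized. Conditionally on the label, draw an early point $(S_1,U_1)$ and a late point $(S_2,U_2)$. A uniformly chosen one of the two has the law of normalized $\nu$, so this is a 2-coupling. It satisfies $S_1+W_2\ge1$, and

$$\mu=\frac{B(1)}{1+B(1)}=\frac1{1+F(0)}=\frac1\gamma.$$

Proposition 6(b) completes the proof. ∎

## 6. Hypergraph matching: proof of Theorem 3

### The lower bound

We use nested rounds with a random stopping time, in the spirit of [9, 13]. The offline vertex set is $[d]\times[n]$. Identify $e=(i_1,\dots,i_d)$ with the edge $\{(j,i_j):j\in[d]\}$, and put

$$Q_t(e)=am\sum_j\frac t{i_j}.$$

Round $t$ presents every $e\in[t]^d$ with $Q_t(e)\ge1$, at value $\min\{\theta,Q_t(e)\}$. When $\theta=1$, repeated edges may be omitted. The input stops after a random round $T\le n$, where $\mathbb P(T\ge t)=1/t$ for $t\le n$. Thus $\mathbb ET=H_n$.

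Suppose a deterministic algorithm assigns $x_{t,e}$ to $e$ in round $t$ of the full input. By the capacity constraints, its expected value is at most

$$\sum_{t,e}\frac{Q_t(e)}t\,x_{t,e}=am\sum_{j,i}\frac1i\sum_{t,\ e\ni(j,i)}x_{t,e}\le dam\,H_n=\frac{H_n}c.$$

For the optimum after round $t$, take the $U_j$ of Lemma 5 and let $J=(\lfloor tU_j\rfloor)_{j\in[d]}$. Set $x_e=t\,\mathbb P(J=e)$ for $e\in[t]^d$. Every vertex then has load at most 1.

With probability at least $1-d/t$, no coordinate of $J$ is zero. In that event $Q_t(J)\ge Q\ge1$, so $J$ is a presented edge. The value of $x$ is therefore at least $tC/c-d\theta$.

Hence $\mathbb E\,\mathrm{OPT}\ge H_nC/c-d\theta$, and letting $n\to\infty$ gives the lower bound $C$. Giving each edge its own online vertex transfers this bound to vertex arrivals.

### The threshold function

With $\xi$ and $\eta$ as in (1), put $w_-=am/\eta\le a$ and $w_+=am/\xi\ge m$. Consider the polygonal path in the $(w,\psi)$-plane through the points

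$$(w_-,0),\quad(a,0),\quad(m,1),\quad(w_+,1).$$

Along this path, the quantity

$$\pi=w-w_-+d\,w_-\psi$$

increases strictly from 0 to $w_++(d-1)w_-=\theta$. So $w$ and $\psi$ are continuous functions of $\pi\in[0,\theta]$. By Lemma 4,

$$\int_0^\theta\frac{d\pi}{w(\pi)}=\ln\frac{w_+}{w_-}+d\,w_-c=\ln\frac\eta\xi+\frac1\eta=C.$$

Define $\Pi$ by $\Pi(0)=0$ and $\Pi'=C\,w(\Pi)$. Then $\Pi(1)=\theta$. Extend $\Pi$ beyond 1 with slope 1. A vertex with load $\ell$ has *price* $\Pi(\ell)$.

**Lemma 7.** *Let $p\in[1,\theta]$, and let $\pi_i$ be at most $d$ nonnegative prices with $\sum_i\pi_i\le p$. Then $\sum_iw(\pi_i)\le p$. If $d\ge3$, then also*

$$p-\sum_i\pi_i+C\sum_iw(\pi_i)\le Cp.$$

*Proof.* Adding zero prices only increases both left-hand sides, so assume there are exactly $d$ prices. Put $E=p-\sum_iw(\pi_i)$ and $\delta=1-\sum_i\psi(\pi_i)$. Then

$$p-\sum_i\pi_i=E+d\,w_-\delta.$$

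We must show that $E\ge0$ and, for $d\ge3$, that this expression is at most $CE$.

If $\delta\le0$, then $0\le p-\sum_i\pi_i\le E$, and both claims follow.

If $\delta>0$, then each $\psi(\pi_i)<1$, so $w(\pi_i)\le a+(m-a)\psi(\pi_i)$. Summing and using $p\ge1$ gives $E\ge(m-a)\delta\ge0$. For $d\ge3$, Lemma 4 then gives

$$E+d\,w_-\delta\le E\Big(1+\frac{da}{m-a}\Big)=\frac E{m-a}\le cE\le CE.\qquad∎$$

### The algorithm

At each arrival, choose values $x\ge0$ for the new edges that maximize the concave function

$$\sum_ep_ex_e-\sum_v\int_0^{\ell_v(x)}\Pi(z)\,dz.$$

Here $\ell_v(x)$ is the resulting load of $v$. Under vertex arrivals, also impose $\sum_ex_e\le1$.

The optimality conditions give a multiplier $u\ge0$ with $u=u\sum_ex_e$ and

$$u+\sum_{v\in e}\Pi(\ell_v(x))\ge p_e,\quad\text{with equality if }x_e>0.\tag{10}$$

Under edge arrivals, $u=0$. The equality in (10) keeps every price at most $\theta$, so every load is at most 1.

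Prices never decrease. By (10), the multipliers and the final prices therefore form a feasible solution of the dual linear program. Their sum is at least OPT.

It remains to bound the growth of this sum at one arrival. Move linearly from 0 to $x$, and let $\pi_v(\lambda)=\Pi(\ell_v(\lambda x))$. The sum grows by

$$\sum_ex_e\int_0^1\Big(u+C\sum_{v\in e}w(\pi_v(\lambda))\Big)\,d\lambda.$$

If $x_e>0$, then (10) gives $0\le u\le p_e-\sum_{v\in e}\pi_v(\lambda)$. By Lemma 7, the integrand is at most $Cp_e$. This uses the first claim of the lemma for edge arrivals and the second for vertex arrivals. Summing over all arrivals gives $\mathrm{OPT}\le C\cdot\mathrm{ALG}$. ∎

## 7. Scope

The ratios are worst cases over instances of unbounded size, and the hard covering instances are very large. The covering algorithm uses finitely many phases, but we claim no polynomial bound on its running time for general coefficients. Theorem 3 does not cover vertex arrivals with $d=2$ and $\theta>1$. The optimal ratio of integral hypergraph matching with unit capacities is not determined here.
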